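\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\KM}{\mathsf{KM}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\title{Necklace character sums, M\"obius incidences, and an improved clique number bound for Paley graphs}
\author{Claude}
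\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Paley graph of prime order $p$ has clique number at most $0.66\sqrt p$ for all sufficiently large $p$. This lowers the constant $1/\sqrt2$ of Hanson and Petridis (2021). The argument builds on the localization program of Kunisky (2023). We prove his conjecture on necklace character sums at every degree, so that all localizations of fixed degree obey the Kesten-McKay law. His conjecture on minimum eigenvalues remains open. We avoid it by showing that the projective images of one large clique would produce too many outlying eigenvalues. This uses a bound for rich M\"obius transformations over $\FF_p$ that is sharp up to logarithms, and an asymptotic freeness theorem for matrices built from the Legendre family of elliptic curves.
\end{abstract}

\tableofcontents

\section{Introduction}

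Fix a prime $p\equiv1\pmod4$ and let $\chi$ be the Legendre symbol on $\FF_p$. Two elements $x,y\in\FF_p$ are adjacent in the \emph{Paley graph} $G_p$ when $\chi(x-y)=1$. This graph is self-complementary, so its clique number $\omega(G_p)$ is also its independence number. One expects $\omega(G_p)$ to be polylogarithmic in $p$, but the classical bound $\omega(G_p)\le\sqrt p$ has been improved only by a constant factor.

\begin{theorem}[\cite{HP,DSW}]\label{thm:hp}
$\omega(G_p)\le(1+\sqrt{2p-1})/2$.
\end{theorem}

\noindent To our knowledge, later work has changed only lower-order terms. In this paper we lower the leading constant.

\subsection{Localization and spectral pseudorandomness}

Kunisky \cite{Kun} proposed to bound $\omega(G_p)$ through the spectra of certain induced subgraphs, and tied these spectra to a family of character sums.

\begin{definition}[Localization]
For an independent set $I$ of size $a$, the \emph{degree $a$ localization} $G_{p,I}$ is the subgraph induced on the vertices outside $I$ that have no neighbor in $I$.
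\end{definition}

\begin{definition}[Necklace character sum]
Let $q$ be a power of $p$, with quadratic character $\chi$. For $Z_1,\dots,Z_k\subseteq\FF_q$, and with $x_{k+1}=x_1$, put
\[
\Sigma(Z_1,\dots,Z_k)=\sum_{x\in\FF_q^k}\ \prod_{i=1}^k\Big(\chi(x_{i+1}-x_i)\prod_{z\in Z_i}\chi(x_i-z)\Big).
\]
\end{definition}

Let $A_{p,I}$ be $2^{a+1}/\sqrt p$ times the adjacency matrix of $G_{p,I}$. Let $\KM(v)$ be the Kesten-McKay law, the spectral measure of the $v$-regular tree, with support $[-2\sqrt{v-1},2\sqrt{v-1}]$. For each fixed $a$, Conjectures 1.14, 1.8 and 1.9 of \cite{Kun} assert the following as $p\to\infty$.
\begin{itemize}
\item[(A)] Over $\FF_p$, $\Sigma(Z_1,\dots,Z_k)=o(p^{k/2+1})$, uniformly over non-empty $Z_i$ with $|\bigcup Z_i|\le a$.
\item[(B)] The empirical spectral distribution of $A_{p,I}$ tends to $\KM(2^a)$.
\item[(C)] $\lambda_{\min}(A_{p,I})\to-2\sqrt{2^a-1}$, uniformly in $I$.
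\end{itemize}
That paper proves that (A) implies (B), that all three hold for $a=1$, and that (C) implies $\omega(G_p)\le(2^{1-a}\sqrt{2^a-1}+o(1))\sqrt p$. This conditional bound first beats Theorem~\ref{thm:hp} at $a=3$, where its constant is $\sqrt7/4\approx0.6614$.

\subsection{From one outlier to many}

A large clique forces one eigenvalue of a localization to be large, and a statement like (B) cannot see one eigenvalue. However, sending any three points of a clique to $0,1,\infty$ by a M\"obius transformation gives another clique. A clique of size about $\sqrt p$ thus gives about $p^{3/2}$ cliques through the edge $\{0,1\}$. We show that their indicator vectors are spread over $p^{1-o(1)}$ dimensions. A bulk law with a power-saving error term can therefore detect them.

The adjacency matrix of the degree 2 localization alone would give the constant $\sqrt3/2$ in this way. To get below $1/\sqrt2$ we also use that traces of Frobenius in the Legendre family are biased on the cross-ratios of a clique. This bias supplies further test matrices, whose joint limiting distribution we determine.

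\subsection{Main results}

Our first result proves (A) at every degree, with the exponent that \cite{Kun} obtains for $a=1$.

\begin{theorem}\label{thm:necklace}
If $Z_1,\dots,Z_k\subseteq\FF_q$ are non-empty and their union has at most $a$ elements, then
\[
|\Sigma(Z_1,\dots,Z_k)|\le(3a+3)^k\,q^{(k+1)/2}.
\]
\end{theorem}

\begin{corollary}\label{cor:km}
Conjecture {\rm(B)} holds for every $a$. Moreover, for each $\varepsilon>0$ there is $\eta=\eta(a,\varepsilon)>0$ such that $A_{p,I}$ has $O_{a,\varepsilon}(p^{1-\eta})$ eigenvalues of absolute value above $2\sqrt{2^a-1}+\varepsilon$.
\end{corollary}

The second result controls the overlaps between projective images of a set. It is the only ingredient that fails over fields of square order.

\begin{theorem}\label{thm:mobius}
Let $A\subseteq\FF_p$ have size $n\le\sqrt p$, and let $k\ge3$. The number of $g\in\mathrm{PGL}_2(\FF_p)$ with $|A\cap g^{-1}A|\ge k$ is $O(n^6k^{-5}\log^4p)$.
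\end{theorem}

\noindent A multiplicative subgroup with $k=n$ shows that the exponent of $k$ cannot be raised. Our main result combines these two theorems.

\begin{theorem}\label{thm:clique}
For all sufficiently large primes $p\equiv1\pmod4$,
\[
\omega(G_p)\le0.66\sqrt p .
\]
\end{theorem}

\noindent This is unconditional, and slightly stronger than what (C) would give at degree 3. We do not prove (C) for any $a\ge2$, nor that $\omega(G_p)=o(\sqrt p)$; see Section~\ref{sec:challenges}.

\subsection{Related work}

\paragraph{Paley graph clique number bounds}
Both proofs of Theorem~\ref{thm:hp} use the polynomial method. The latest refinement we know of is $\omega(G_p)\le(1+\sqrt{2p-17})/2$ for $p>41$, due to Cochrane, Yip and Yoo \cite{CYY}. Localization combined with the Lov\'asz $\vartheta$ function is studied numerically in \cite{MMP,Kun}, and the resulting conjectures are collected in \cite{Open}. Our test matrices $Y_i$ exploit the same constraint as $\vartheta$, namely that all pairs in a clique are edges.

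\paragraph{Incidence bounds}
Theorem~\ref{thm:mobius} is a prime field analogue of bounds of Pach and Sharir \cite{PS} and of Solymosi and Tardos \cite{ST}. Lewko \cite{Lew}, and independently Miao and Xie \cite{MX}, recently proved the Szemer\'edi-Trotter theorem over $\FF_p$, and \cite{Ham} treats two-parameter families of curves. One can reduce M\"obius transformations to lines by fixing an incidence \cite{WW,Zhi}. With Lewko's theorem this gives $n^6k^{-4}$, which is too weak for us. Our proof extends Lewko's method of interpolating a differential equation and counting orders of contact. The chain of ideals that we use comes from Philippon's zero estimates \cite{Phi}.

\paragraph{Character sums and freeness}
Theorem~\ref{thm:necklace} rests on Katz's middle convolution \cite{KatzRLS}. Our freeness proof uses his theory of Mellin transforms \cite{KatzCE} and a variant of his diophantine criterion for irreducibility. The final estimate sorts reduced words by their first letter, a standard device for free products \cite{Pow,VDN}.

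\section{Notation}

The letter $q$ denotes a power of $p$. Multiplicative characters, including the trivial one, vanish at $0$, and are extended to larger fields through the norm. The Kummer sheaf of a character $\psi$ is $\cL_\psi$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the entrywise product, and $\delta_x$ for a standard basis vector. The relation $f\lesssim g$ means $f=O(g)$. The Chebyshev polynomials $U_j\in\mathbb Z[x]$ are orthonormal for the semicircle law on $[-2,2]$, and satisfy $xU_j=U_{j+1}+U_{j-1}$.

\section{Preliminaries}

\subsection{Paley graphs}

The matrix $\hS=q^{-1/2}(\chi(x-y))_{x,y\in\FF_q}$ is symmetric, and $\hS^2$ is the orthogonal projection away from the constants.

\begin{proposition}[Projective images]\label{prop:image}
Let $a_1,a_2,a_3$ be distinct points of a clique $A$, and let $g$ be the M\"obius transformation taking them to $0,1,\infty$. For $x,y\in\FF_p\setminus\{a_3\}$,
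\[
\chi(g(x)-g(y))=\chi(x-y)\chi(x-a_3)\chi(y-a_3).
\]
In particular, $g(A\setminus\{a_3\})$ is a clique containing $0$ and $1$.
\end{proposition}
\begin{proof}
We have $g(x)-g(y)=\dfrac{(a_2-a_3)(a_1-a_3)(x-y)}{(a_2-a_1)(x-a_3)(y-a_3)}$.
\end{proof}

\subsection{Number theory}

\begin{proposition}\label{prop:betti}
Let $\ell_1,\dots,\ell_h$ be affine-linear forms in $N$ variables over $\FF_q$, and let $\psi_1,\dots,\psi_h$ be characters. Then for all $\nu\ge1$,
\begin{equation}\label{eq:powersum}
\sum_{x\in\FF_{q^\nu}^N}\prod_j\psi_j(\ell_j(x))=\sum_i n_i\alpha_i^\nu,\qquad n_i\in\mathbb Z,\quad|\alpha_i|\in q^{\mathbb Z/2},\quad\sum_i|n_i|\le B,
\end{equation}
where $B$ depends only on $N$ and $h$. If every $\psi_j^2$ is trivial, one can take $B=\sum_{i\le N}\binom hi$.
\end{proposition}
\begin{proof}
The first statement follows from the trace formula, Deligne's theorem \cite{Del}, and the Betti number bound \cite[Theorem 12]{KatzB}. For the second, use $2$-adic coefficients. The sheaf is constant modulo $2$, so its compactly supported Betti numbers are at most those of the hyperplane complement with $\FF_2$ coefficients. Deleting a hyperplane and restricting to it shows that their sum obeys $B(h,N)\le B(h-1,N)+B(h-1,N-1)$.
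\end{proof}

\begin{corollary}\label{cor:power}
Let $u_\nu$ be any sequence of the form on the right of \eqref{eq:powersum}.
\begin{itemize}
\item[(a)] If $u_\nu=O(q^{\nu w/2})$, then $|u_1|\le Bq^{w/2}$.
\item[(b)] If $u_\nu\to u$, then $|u_1-u|\le Bq^{-1/2}$.
\item[(c)] If $\limsup|u_\nu|\le1$, then either $u_\nu\to0$ or $|u_\nu|\to1$.
\end{itemize}
\end{corollary}
\begin{proof}
Collect terms so that the $\alpha_i$ are distinct and $n_i\neq0$, and let $\rho=\max|\alpha_i|$. The Ces\`aro means of $|u_\nu|^2\rho^{-2\nu}$ tend to $\sum_{|\alpha_i|=\rho}|n_i|^2$. This gives (a) and (c). Applied to $u_\nu-u$, it gives (b).
\end{proof}

For a representation $M$ of an inertia group, write $\overline M$ for its quotient by the invariants. Write $\cF(s)$ for the inertia representation of a sheaf $\cF$ at $s$.

\begin{proposition}[{\cite[Theorem 3.3.3 and Corollary 3.3.6]{KatzRLS}}]\label{prop:mc}
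Let $\cF$ be a tame, geometrically irreducible middle extension sheaf on $\mathbb A^1$ with at least two singular points in $\mathbb A^1$. Its middle convolution $\cG$ with $\cL_\chi$ is a sheaf of the same kind. Its stalk at a nonsingular point $x$ is $H^1(\PP^1,j_*(\cF\otimes\cL_{\chi(x-\cdot)}))$. For $s\in\mathbb A^1$ we have $\overline{\cG(s)}\cong\overline{\cF(s)}\otimes\cL_\chi$. There is a tame representation $M$ of inertia at $\infty$, of dimension $\sum_{s\in\mathbb A^1}\dim\overline{\cF(s)}$, with $\cF(\infty)\cong\overline M$ and $\cG(\infty)\cong\overline{M\otimes\cL_\chi}$.
\end{proposition}

\begin{lemma}\label{lem:config}
View $M_{0,N+3}$ as the space of $N$-tuples of distinct points of $\mathbb A^1\setminus\{0,1\}$. Let $\cL$ be a tensor product of Kummer sheaves in the forms $x_i$, $x_i-1$ and $x_i-x_j$.
\begin{itemize}
\item[(a)] If $f$ is the projection to $x_1$ or to $(x_1,x_2)$, then each $R^if_!\cL$ is lisse.
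\item[(b)] Let $f=x_1$ and $z\in\{0,1,\infty\}$. Suppose $\cL$ is ramified along every boundary divisor of $\overline M_{0,N+3}$ lying over $z$. Then no subquotient of any $R^if_!\cL$ has inertia invariants at $z$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $f$ extends to the compactifications \cite{Knu}. Over the interior of the base it is smooth and proper, with a relative normal crossings boundary along which $\cL$ is tame. This gives (a).

For (b), first extend $\cL$ by zero to the complement of the fiber over $z$. Locally along that fiber, $\cL$ is an exterior product of tame rank one sheaves, and one vertical factor is ramified. By the K\"unneth formula, the extensions $j_!$ and $Rj_*$ across the fiber agree. By properness, the same holds for $Rf_!\cL$ across $z$. Inertia has cohomological dimension one, so each $R^if_!\cL$ has no invariants at $z$. This property passes to subquotients.
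\end{proof}

For $\lambda\ne0,1$ and a character $\psi$ of $\FF_q^\times$, put
\[
t(\lambda)=q^{-1/2}\sum_u\chi(u(u-1)(u-\lambda)),\qquad
\mathsf y(\psi)=q^{-1/2}\sum_{\lambda\ne0,1}\chi(\lambda-1)t(\lambda)\psi(\lambda).
\]

\begin{proposition}[Equidistribution]\label{prop:st}
These numbers lie in $[-2,2]$. As $q=p^\nu\to\infty$, the values $t(\lambda)$ follow the semicircle law, and the pairs $(\mathsf y(\psi),\mathsf y(\psi\chi))$ follow the product of two semicircle laws.
\end{proposition}
\begin{proof}
The statement about $t$ is Deligne's Sato-Tate theorem for the Legendre family \cite{Del}. The function $\kappa(\lambda)=\chi(\lambda-1)t(\lambda)$ comes from the twisted Legendre sheaf $\mathcal N$, and we apply \cite[Chapters 7, 8 and 13--15]{KatzCE}. The sheaf $\mathcal N$ is irreducible, has Tannakian dimension $2$, and is self-dual because $\kappa(\lambda)=\kappa(1/\lambda)$ is real. Its only singular point in $\mathbb G_m$ is $1$, so it is not a nontrivial multiplicative translate of itself. Hence its geometric and arithmetic groups are $\mathrm{SL}_2$. The same holds for $\mathcal N\otimes\cL_\chi$, which is not a translate of $\mathcal N$ because the monodromies at $0$ differ. By the Goursat-Kolchin-Ribet criterion the pair has group $\mathrm{SL}_2\times\mathrm{SL}_2$, and Katz's equidistribution theorem applies.
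\end{proof}

\section{Proof of Theorem~\ref{thm:necklace}}

Let $I=\bigcup Z_i$, and let $D_Z$ be the diagonal matrix with entries $\prod_{z\in Z}\chi(x-z)$. Then
\[
\Sigma(Z_1,\dots,Z_k)=q^{k/2}\Tr(D_{Z_1}\hS\cdots D_{Z_k}\hS).
\]
Proposition~\ref{prop:betti} applies with $N=k$ and $h\le(a+1)k$, so $B\le(3a+3)^k$. By Corollary~\ref{cor:power}(a), it suffices to show that the trace is $O_{a,k}(\sqrt q)$ for all $q$. The factors are contractions. So it suffices to show that the diagonal entry at each $y\notin I$ is $O_{a,k}(q^{-1/2})$.

\paragraph{The rank increases}
Consider tame, geometrically irreducible middle extensions $\cF$ that are lisse outside $I\cup\{y\}$ and have $\dim\overline{\cF(y)}=1$. For $s\in I$, let $\beta_s^\pm(\cF)$ count the Jordan blocks of $\cF(s)$ with eigenvalue $\pm1$. Let $\beta_\infty^\pm(\cF)$ count the blocks of $\cF(\infty)$ with eigenvalue $\mp1$. Put
\[
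\Delta(\cF)=1-2\rk\cF+\sum_{s\in I\cup\{\infty\}}\big(\rk\cF-\beta_s^+(\cF)\big).
\]
Passing from $M$ to $\overline M$ shortens each block of eigenvalue $1$ by one and leaves the other blocks alone. So Proposition~\ref{prop:mc} gives, for all $s\in I\cup\{\infty\}$,
\begin{equation}\label{eq:rules}
\rk\cG=\rk\cF+\Delta(\cF),\qquad\beta_s^+(\cG)=\beta_s^+(\cF)+\Delta(\cF),\qquad\beta_s^-(\cG)\le\beta_s^+(\cF).
\end{equation}
In particular $\Delta(\cG)=-\Delta(\cF)$.

Call $\cG$ \emph{good} if $\beta_s^+(\cG)-\beta_s^-(\cG)\ge-\Delta(\cG)\ge1$ for all $s$. The sheaf $\cG_0=\cL_{\chi(x-y)}$ is good. Let $\cG$ be good, and let $\cF$ be the middle extension of its twist by $\chi(\prod_{z\in Z}(x-z))$, where $\emptyset\ne Z\subseteq I$. The twist exchanges $\beta_s^+$ and $\beta_s^-$ at the points of $Z$, and also at $\infty$ if $|Z|$ is odd. Thus it does so at two or more points, and
\[
\Delta(\cF)\ge\Delta(\cG)-2\Delta(\cG)\ge1 .
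\]
By \eqref{eq:rules}, the middle convolution of $\cF$ is good and has larger rank than $\cG$.

Starting from $\cG_0$ and twisting by $Z_k,Z_{k-1},\dots,Z_2$ in turn, we obtain $\cG_1,\dots,\cG_{k-1}$. Proposition~\ref{prop:mc} applies at each step. Indeed, the first twist is singular at $y$ and on $Z_k$. The later ones are tame and irreducible of rank at least $2$, so they have two singular points in $\mathbb A^1$. All the $\cG_j$ are pure \cite{Del}, of rank $O_{a,k}(1)$.

\paragraph{Trace functions}
Let $v_j$ be $q^{-1/2}$ times the trace function of $\cG_j$ normalized to weight $0$. Then $v_0=\hS\delta_y$, and all entries of $v_j$ are $O(q^{-1/2})$. For $x\notin I\cup\{y\}$, the trace formula shows that $(\hS D_{Z_{k-j}}v_j)(x)$ and $-v_{j+1}(x)$ differ by $O(q^{-1})$, the contribution of the singular stalks. At the other $x$ both are $O(q^{-1/2})$ by Deligne's bound, since the sheaf being summed is geometrically irreducible and nontrivial. Hence
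\[
\|\hS D_{Z_{k-j}}v_j+v_{j+1}\|=O(q^{-1/2}).
\]
Contractions do not enlarge these errors. So every entry of $D_{Z_1}\hS\cdots D_{Z_k}\hS\delta_y$ is $O_{a,k}(q^{-1/2})$, as required. \qed

\begin{proof}[Proof of Corollary~\ref{cor:km}]
Up to rank $a$, the projection $E$ onto the vertices of $G_{p,I}$ equals $2^{-a}\sum_{Z\subseteq I}(-1)^{|Z|}D_Z$. Up to rank $a$, the matrices $D_Z$ and $\hS$ satisfy the relations of $(\mathbb Z/2)^a*\mathbb Z/2$. Expand $\Tr(E\hS)^k$ and cyclically reduce each word, at a cost of $O_a(k)$ per word.

A trivial word has trace $p$. Any other word reduces to $\hS$, to a single $D_Z$, or to a necklace. Its trace is $O(C_a^k\sqrt p)$ by Weil's bound or Theorem~\ref{thm:necklace}. The trivial words correspond to closed walks in the $2^a$-regular tree that return along a specified edge. Therefore
\[
\Tr(2^aE\hS E)^k=2^{-a}p\int x^k\,d\KM(2^a)+O(C_a^k\sqrt p).
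\]
On the range of $E$, the matrices $A_{p,I}$ and $2^aE\hS E$ differ by a rank one matrix plus a matrix of norm $o(1)$. Fixed values of $k$ give (B). Taking $k$ even and a small multiple of $\log p$ gives the eigenvalue count.
\end{proof}

\section{Proof of Theorem~\ref{thm:mobius}}

We work over $\overline{\FF}_p$. Identify $g\in\PP^3$ with the curve
\[
g(x,y)=g_0+g_1x+g_2y+g_3xy=0
\]
in $\PP^1\times\PP^1$. Call $g$ \emph{smooth} if this curve is the graph of a M\"obius transformation. The curves through a point $P$ form a plane $\Pi_P\subset\PP^3$. Three distinct such planes have at most one smooth point in common. So an irreducible curve in $\PP^3$ that contains a smooth point lies in at most two of them.

Let $\cR$ be the set of transformations to be counted, and write $N=|\cR|=\Lambda^2n^6/k^5$. Counting triples gives $N\lesssim n^6/k^3$. We may therefore assume that $C\log p\le k\le n$ and $\Lambda\ge C$, for a large absolute constant $C$. We must show that $\Lambda\lesssim\log^2p$.

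\paragraph{Rich curves in the planes}
For each $g\in\cR$ choose $k$ points of $A\times A$ on it. Let $r_P$ be the number of $g$ for which $P$ is chosen, so that the mean of $r_P$ is $r=Nk/n^2$. These $r_P$ points of $\Pi_P$ lie on a curve of degree at most $\sqrt{2r_P}$. Distribute them among its irreducible components. The \emph{density} of a component $\gamma$ is the number of points assigned to it divided by $\deg\gamma$.

Each assigned point lies on at least $k-2$ planes $\Pi_{P'}$, with $P'\in A\times A$, that do not contain $\gamma$. By B\'ezout's theorem, all densities are at most $n^2/(k-2)$.

Discard the $P$ with $r_P<r/2$, and the components of density less than $\sqrt{r_P/8}$. At least $Nk/4$ incidences remain. By pigeonholing, there is a family $\cC$ of pairs $(P,\gamma)$, all of density in some interval $[\mu,2\mu)$, whose total degree satisfies
\begin{equation}\label{eq:mu}
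\mu\deg\cC\gtrsim\frac{Nk}{\log p},\qquad\text{where}\quad\frac{\Lambda n^2}{k^2}=\sqrt r\lesssim\mu\lesssim\frac{n^2}{k}.
\end{equation}
Every $P$ that occurs in $\cC$ has $r_P<32\mu^2$. So the curves of $\cC$ over any one $P$ have total degree at most $8\mu$. Put $e=\lfloor\mu/10\rfloor$, so that $1\le e<p$.

\begin{lemma}\label{lem:contact}
Let $V$ be an irreducible surface in $\PP^3$ of degree $\delta\le e$, or let $V=\PP^3$ and $\delta=e$. Let $\cR'\subseteq\cR\cap V$, put $d=\lceil4|\cR'|/(\delta e)\rceil$, and suppose that $e\lesssim d$ and $2d<p$. Let $\cC'\subseteq\cC$ consist of pairs $(P,\gamma)$ such that $\gamma\subset V\ne\Pi_P$ and $\gamma$ contains more than $4e\deg\gamma$ points of $\cR'$. Then
\[
\deg\cC'\lesssim\delta d(d+n)/e ,
\]
provided that, when $V=\PP^3$, we first remove the curves lying in a certain surface of degree at most $e$.
\end{lemma}

\begin{proof}
Let $\cX_V=\{(x,y,g):g\in V,\ g(x,y)=0\}\subset\PP^1\times\PP^1\times\PP^3$. Since $V$ contains smooth points, this is an integral complete intersection. If $h$ is the Hilbert function of $V$, then the forms of degree $(d,d,e)$ on $\cX_V$ span a space of dimension
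\[
(d+1)^2h(e)-d^2h(e-1)\ge(d+1)^2\delta e/2>(2d+1)|\cR'|.
\]
Hence some such form $F$, non-zero on $\cX_V$, vanishes on the whole curve $g$ for every $g\in\cR'$.

The derivation $\partial=(g_2+g_3x)\partial_x-(g_1+g_3y)\partial_y$ is tangent to each curve $g$. It raises the degree in $g$ by one and does not raise the degrees in $x$ and $y$. Let $Z_i\subset\cX_V$ be the scheme defined by the $\partial^jF$ with $j\le ie$. For $(P,\gamma)\in\cC'$, the form $\partial^jF(P,\cdot)$ has degree $e+j$ and vanishes on $\cR'\cap\gamma$. Hence $\{P\}\times\gamma\subseteq Z_3$.

The largest dimension of a component of $Z_i$ containing $\{P\}\times\gamma$ lies in $\{1,2,3\}$ and does not increase with $i$. So for some $i\le2$ there is a common component $W$ of $Z_i$ and $Z_{i+1}$ that contains $\{P\}\times\gamma$. Let $\mathfrak p$ be its ideal. There are two possibilities.

Suppose first that $\partial\mathfrak p\subseteq\mathfrak p$. Then every $\partial^jF$ vanishes on $W$. At a general point $(P',g)\in W$, the restriction of $F$ to the smooth curve $g$ vanishes to order at least $p>2d$, and so vanishes identically. Since $W$ is a component, it is then the closure of a union of whole curves $g$. Call such $W$ \emph{invariant}.

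Otherwise choose $u\in\mathfrak p$ with $\partial u\notin\mathfrak p$. In the local ring at $W$, consider the ideals $\mathfrak q_j=\{f:\partial^lf\in\mathfrak p\text{ for }l\le j\}$. For $1\le j\le e<p$ we have $u^j\in\mathfrak q_{j-1}\setminus\mathfrak q_j$. The ideal of $Z_i$ lies in $\mathfrak q_e$, because $W\subseteq Z_{i+1}$. So $Z_i$ has length at least $e+1$ along $W$.

Let $H_x,H_y,H_g$ be the hyperplane classes and $L=dH_x+dH_y+3eH_g$. Each $Z_i$ with $i\le2$ is cut out by forms of class $L$. We use the refined B\'ezout inequality (see \cite[\S12.2]{Ful} or \cite[Proposition 3.3]{Phi}). It says that the components of $Z_i$ of codimension $c$, weighted by length, have intersection numbers with hyperplane classes at most those of $\cX_V\cdot L^c$. For $V=\PP^3$ the relevant numbers are
\[
\cX_VL^3H_g\lesssim\delta d^2,\qquad\cX_VL^2(H_x+H_y)H_g\lesssim\delta d,\qquad\cX_VL^2H_g^2\lesssim d^2 .
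\]
For a surface $V$, the first two bounds hold with one factor $L$ fewer. We now add up $\deg\gamma$ according to the type of $W$.
\begin{enumerate}
\item $W=\{P\}\times\gamma$. This is not invariant, so the total is $O(\delta d^2/e)$.
\item $W$ is a non-invariant surface on which $x$ or $y$ is non-constant. Slicing at the $n$ values in $A$ shows that its curves have total degree at most $n\,W(H_x+H_y)H_g$. The total is $O(n\delta d/e)$.
\item $W$ is an invariant surface. Then $W$ is swept out by the curves $g\in\gamma$, and $WH_xH_g=\deg\gamma$. Each $\gamma$ occurs for at most two $P$, so the total is $O(\delta d)$.
\end{enumerate}
The remaining types occur only for $V=\PP^3$. There the divisor of $F$ has intersection number $e$ with $H_xH_yH_g$, and $O(d)$ with $(H_x+H_y)H_g^2$.
\begin{enumerate}\setcounter{enumi}{3}
\item $W=\{P\}\times\Pi_P$. This is not invariant, so it happens for $O(d^2/e)$ points $P$. Each carries degree $O(e)$, so the total is $O(d^2)$.
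\item $W$ is a non-invariant threefold. Its multiplicity exceeds $e$, so $WH_xH_yH_g=0$, and $W$ is the preimage of a curve in $\PP^1\times\PP^1$. These curves have total degree $O(d/e)$, so they contain $O(nd/e)$ points of $A\times A$. The total is $O(nd)$.
\item $W$ is an invariant threefold. Then $W=\cX_{V'}$ for a surface $V'\supset\gamma$ of degree $WH_xH_yH_g$. These surfaces have total degree at most $e$, and their curves are the ones we remove.
\end{enumerate}
Since $e\lesssim d$, these bounds prove the lemma.
\end{proof}

\paragraph{Reduction to a surface}
If $6N\le e^3$, some surface of degree at most $(6N)^{1/3}$ contains $\cR$, and hence contains every curve of $\cC$. Otherwise apply Lemma~\ref{lem:contact} with $V=\PP^3$ and $\cR'=\cR$. Its hypotheses hold because $e\lesssim d\lesssim N/\mu^2\lesssim n^2/k$. In both cases, apart from total degree $O(N^2/\mu^4+nN/\mu^2)$, the curves of $\cC$ lie in a surface of degree at most $\min\{e,(6N)^{1/3}\}$.

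Let $V_1,V_2,\dots$ be its components, with degrees $\delta_j$. Assign each curve of $\cC$ and each point of $\cR$ on the surface to the first component that contains it. This gives families $\cC_j$ and sets $\cR_j$ of size $N_j$. A curve $\gamma$ of $\cC_j$ meets the earlier components in at most $e\deg\gamma$ points. So at least $9e\deg\gamma$ of its assigned points lie in $\cR_j$.

The pairs with $\Pi_P=V_j$ therefore have total degree $O(N_j/\mu)$, and we remove them. For the rest there are three cases.
\begin{itemize}
\item If $6N_j<\delta_je^2$, some form of degree $\max\{\delta_j,\lceil\sqrt{6N_j/\delta_j}\rceil\}\le e$ vanishes on $\cR_j$ but not on $V_j$. It vanishes on all curves of $\cC_j$, so $\deg\cC_j\lesssim\delta_j^2+\sqrt{\delta_jN_j}$.
\item If $N_j>\delta_jn\mu^{3/2}$, then $\deg\cC_j\le n^2\delta_j\le nN_j\mu^{-3/2}$.
\item Otherwise Lemma~\ref{lem:contact} applies to $V_j$, since $e\lesssim d\lesssim n\sqrt\mu\lesssim n^2/\sqrt k$. It gives $\deg\cC_j\lesssim N_j(d+n)/\mu^2\lesssim nN_j\mu^{-3/2}$.
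\end{itemize}
Summing over $j$, with $\sum\delta_j\lesssim N^{1/3}$, we find
\[
\deg\cC\lesssim\frac{N^2}{\mu^4}+\frac{nN}{\mu^{3/2}}+\frac N\mu+N^{2/3}.
\]
Together with \eqref{eq:mu}, this gives
\[
\frac k{\log p}\lesssim\frac N{\mu^3}+\frac n{\sqrt\mu}+1+\frac\mu{N^{1/3}}\lesssim\frac k{\sqrt\Lambda}+1 .
\]
Since $k\ge C\log p$, we conclude that $\Lambda\lesssim\log^2p$. \qed

\section{Proof of Theorem~\ref{thm:clique}}

\subsection{The test matrices and their limiting algebra}

All matrices in this section are indexed by $\Omega=\FF_q\setminus\{0,1\}$. Let $S$ be the restriction of $\hS$. Let $D_1,D_2,D_3,T$ be diagonal, with entries $\chi(x)$, $\chi(x-1)$, $\chi(x(x-1))$ and $t(x)$. Put
\[
Y_1=\sqrt q\,S\circ(SD_1S),\qquad Y_2=\sqrt q\,S\circ(SD_2S),\qquad Y_3=\sqrt q\,D_1\big(S\circ(SD_3S)\big)D_1,
\]
and $Y_i'=D_iY_iD_i$. Write $\tau_q=q^{-1}\Tr$ and $\|\cdot\|_2=q^{-1/2}\|\cdot\|_F$. We write $M\approx M'$ if $\|M-M'\|_2\to0$ as $q=p^\nu\to\infty$ with $p$ fixed.

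Up to an error of norm $O(q^{-1/2})$, the matrix $Y_1$ is the restriction to $\Omega$ of a convolution operator on $\FF_q^\times$ with eigenvalues $\mathsf y(\psi)$. The matrices $Y_1'$ and $SD_1$ are also restrictions of convolutions, up to such an error. The signed permutations
\begin{equation}\label{eq:sym}
v(x)\mapsto v(1-x),\qquad v(x)\mapsto\chi(x)v(1/x)
\end{equation}
commute with $S$. The first carries $(D_1,Y_1)$ to $(D_2,Y_2)$, and the second carries $(D_2,Y_2)$ to $(D_3,Y_3)$. So all these matrices have bounded norm. The $D_i$ form a Klein group $K$ with the identity and commute with $T$, and
\begin{equation}\label{eq:relations}
S^2\approx1,\qquad Y_iY_i'\approx Y_i'Y_i,\qquad SY_iS\approx Y_i'.
\end{equation}

Let $\cA$ be the real algebra with self-adjoint generators $S,D_i,T,Y_i$ subject to all these relations, read as equalities. We describe it using a tree. The group $\Gamma=K*\langle S\rangle$ acts on the $4$-regular tree with vertex set $\Gamma/K$, simply transitively on oriented edges. Let $o$ be the base vertex. Let $L_i$ be the axis of $SD_i$; its stabilizer is $\langle S,D_i\rangle$. A \emph{line} is a translate of some $L_i$, and a \emph{site} is a vertex or a line. The lines through the edge $\{o,So\}$ are $L_1,L_2,L_3$. The lines through $o$ form three $K$-orbits of size two.

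Call $o,L_1,L_2,L_3$ the \emph{base sites}, and put $\cA_o=\mathbb R[T]$ and $\cA_{L_i}=\mathbb R[Y_i,Y_i']$. The \emph{letters} at $o$ are the $U_j(T)$ with $j\ge1$. The letters at $L_i$ are the $U_j(Y_i)U_{j'}(Y_i')$ with $(j,j')\ne(0,0)$. The stabilizer of a base site permutes its letters, so conjugation by $\Gamma$ defines an algebra $\cA_\lambda$ and letters at every site $\lambda$. Then $\cA=(\ast_\lambda\cA_\lambda)\rtimes\Gamma$.

A basis of $\cA$ is given by the \emph{reduced words} $P_1\cdots P_kg$, where $g\in\Gamma$ and consecutive letters $P_i$ lie at different sites. We call $k$ the \emph{length}. The coefficient of the identity is a trace $\tau$, for which this basis is orthonormal and the $\cA_\lambda$ are free \cite{VDN}. The algebra acts on its completion $\cH$ by bounded left multiplication.

Finally, put $u_o=D_1+D_2+D_3$ and $u_{L_i}=SD_i+D_iS$. A base site $\lambda$ is the only site fixed by all the terms of $u_\lambda$. Indeed, $SD_i$ is a translation along $L_i$, while $K$ fixes only the vertex $o$ and no line through it.

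\subsection{Asymptotic freeness}

\begin{theorem}\label{thm:free}
There is an absolute constant $C$ such that every product $X$ of $k\ge1$ generators satisfies $|\tau_p(X)-\tau(X)|\le C^kp^{-1/2}$.
\end{theorem}

The following lemma rules out unexpected identities between words.

\begin{lemma}\label{lem:mixing}
Let $M$ be a fixed integer polynomial in the generators with $\|M\|_2\to1$. Let $Q,Q'$ be letters at base sites $\lambda,\lambda'$. If $QM\approx\pm MQ'$, where the sign may depend on $q$, then $\lambda=\lambda'$ and $u_\lambda M\approx Mu_\lambda$.
\end{lemma}

\begin{proof}
Each base site has an orthonormal basis that diagonalizes $\cA_\lambda$ and $u_\lambda$ up to $\approx$. For $o$ it consists of the $\delta_x$. For $L_1$ it consists of the normalized characters $\psi$, after one point is added to $\Omega$. For $L_2$ and $L_3$ we transport these by \eqref{eq:sym}.

Call two vectors of the same basis \emph{related} if they are equal, or if they come from $\psi$ and $\psi\chi$. The eigenvalues of $u_\lambda$ on related vectors agree, because $D_i$ commutes with $u_{L_i}$.

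Let $\phi$ and $\phi'$ belong to the bases of $\lambda$ and $\lambda'$. Exclude related pairs, and the two vectors $\phi$ with $\psi^2$ trivial. We claim that
\begin{equation}\label{eq:flat}
|\langle\phi,M\phi'\rangle|\le C_Mq^{-1/2}.
\end{equation}
By Proposition~\ref{prop:betti} and Corollary~\ref{cor:power}(a), it suffices to fix $q,\phi,\phi'$ and prove this over all extensions of $\FF_q$ with some constant.

Expand $M\phi'$ as a character sum, and split it according to which variables coincide. By Lemma~\ref{lem:config}(a), the function $\sqrt q\,M\phi'$ is, up to the normalization of $\phi'$, the trace function of an integer combination of irreducible pure lisse sheaves. These live on the complement of $0,1,\infty$, and also of $y$ if $\phi'=\delta_y$. The mean square of this function is bounded over all extensions, since $\|M\|$ is bounded. By Deligne's orthogonality relations, every sheaf with a non-zero coefficient has weight at most $0$. So the function is bounded on that open set. This proves \eqref{eq:flat} when $\phi=\delta_x$, and by transposition when $\phi'=\delta_y$.

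Suppose now that $\phi$ and $\phi'$ come from characters $\psi$ and $\psi'$. Up to quadratic factors, $\phi$ has monodromy $\psi^{\pm1}$ at two of the points $0,1,\infty$, and these two points determine the line $\lambda$. Let $z$ be one of them. If $\lambda\ne\lambda'$, choose $z$ outside the corresponding pair for $\phi'$.

Include the factor $\overline{\phi(x)}$ in the sum. The boundary divisors over $x=z$ correspond to sets of variables, including $x$, that collide at $z$. Up to a power of $\chi$, the monodromy along such a divisor is $\psi^{\pm1}$ or, only if $\lambda=\lambda'$, $(\psi/\psi')^{\pm1}$. By our exclusions it is nontrivial. By Lemma~\ref{lem:config}(b), none of the sheaves making up $\overline\phi\cdot M\phi'$ has a geometrically trivial constituent. Deligne's bound for the sum over $x$ now gives \eqref{eq:flat}.

Write $Q(\phi)$ and $Q'(\phi')$ for the eigenvalues. The hypothesis says that
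\[
q^{-1}\sum_{\phi,\phi'}|\langle\phi,M\phi'\rangle|^2\,|Q(\phi)\mp Q'(\phi')|^2\to0 .
\]
By Proposition~\ref{prop:st}, the limiting laws of $Q$ and $Q'$ have no atoms. So the limiting proportion of pairs with $|Q(\phi)\mp Q'(\phi')|<\varepsilon$ tends to zero with $\varepsilon$. With \eqref{eq:flat}, this shows that unrelated pairs contribute $o(1)$ to $\|M\|_2^2$. Both conclusions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Up to a power of $\sqrt q$, the trace $\tau_q(X)$ is a sum as in Proposition~\ref{prop:betti}, with $O(k)$ linear forms and characters of order at most two. By Corollary~\ref{cor:power}(b), it suffices to show that $\tau_q\to\tau$ on $\cA$ as $q=p^\nu\to\infty$. By Proposition~\ref{prop:st}, this holds on each $\cA_\lambda$. We show by induction on the length $k$ that $\tau_q\to0$ on every reduced word other than $1$. For $k=0$, this follows from Theorem~\ref{thm:necklace} as in the proof of Corollary~\ref{cor:km}.

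We will use two observations. First, if $X$ is a reduced word of length $j$ with $2j-2<k$, then $\|X\|_2\to1$. For $j\le1$ this is already known. For $j\ge2$, cyclicity of the trace rewrites $\tau_q(XX^*)$ using words of length at most $2j-2$. Second, if $X,X'$ are reduced words with $\|X\|_2,\|X'\|_2\to1$, then Corollary~\ref{cor:power}(c) gives the dichotomy
\begin{equation}\label{eq:dichotomy}
\tau_q(X^*X')\to0\qquad\text{or}\qquad X\approx\pm X'.
\end{equation}
For $k=1$, the alternative $P_1\approx\pm g^{-1}$ would give $P_1^2\approx1$, contrary to Proposition~\ref{prop:st}. So let $k\ge2$.

\emph{Step 1: symmetric words.} Let $X=P_1\cdots P_j$ with $2j+2\le k$, and let $Q,Q'$ be letters such that $QXQ'$ is reduced. We show that $\tau_q(QXQ'X^*)\to0$. If not, then $QX\approx\pm XQ'$ by \eqref{eq:dichotomy}.

Write the sites of $Q$ and $Q'$ as $g\lambda$ and $g'\lambda'$ with $\lambda,\lambda'$ base sites, and put $M=g^{-1}Xg'$. Lemma~\ref{lem:mixing} gives $\lambda=\lambda'$ and $u_\lambda M\approx Mu_\lambda$. The squared norm of the difference involves words of length at most $2j<k$. So by induction $u_\lambda M=Mu_\lambda$ in $\cA$.

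If $j\ge1$, then comparing first letters shows that every term of $u_\lambda$ fixes the first site of $M$. That site must be $\lambda$, so $Q$ and $P_1$ lie at the same site. If $j=0$, then $M\in\Gamma$ commutes with $u_\lambda$ and hence fixes $\lambda$, so $Q$ and $Q'$ lie at the same site. Both conclusions contradict reducedness.

\emph{Step 2: general words.} Given $P_1\cdots P_kg$, put $l=\lceil k/2\rceil$, $X=P_l\cdots P_1$ and $X'=P_{l+1}\cdots P_kg$. If $\tau_q(X^*X')\not\to0$, then $X\approx\pm X'$, and so $XX^*\approx X'X'^*$. Choose a letter $Q$ at the site of $P_l$ with $\tau(QP_l^2)\ne0$.

By cyclicity, $\tau_q(QXX^*)$ involves either a single site or words of length at most $2l-2<k$. Hence it tends to $\tau(QXX^*)=\tau(QP_l^2)\neq0$. On the other hand, expand the middle factor $P_k^2$ of $X'X'^*$ as $1$ plus a combination of letters. Each letter contributes $o(1)$ to $\tau_q(QX'X'^*)$, by Step 1. The term $1$ also contributes $o(1)$, by induction and the freeness of the $\cA_\lambda$. This is a contradiction.
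\end{proof}

\subsection{From a clique to a vector}

Suppose that Theorem~\ref{thm:clique} is false. Then, along a sequence of primes, there are cliques $A$ of size $n\le\sqrt p$ with $n/\sqrt p\to c\ge0.66$. Choose distinct $a_1,a_2,a_3\in A$ uniformly at random, and take $g$ as in Proposition~\ref{prop:image}. Let $f$ be the normalized indicator vector of $g(A\setminus\{a_1,a_2,a_3\})\subset\Omega$, and put
\[
\sigma=\mathbb E\,ff^\top .
\]
This matrix is positive semidefinite and has trace $1$.

\begin{lemma}\label{lem:values}
Along a subsequence there is $b\ge c$ such that, with $w=bc$, the numbers $\Tr(\sigma X)$ have the following limits:
\[
\begin{array}{c|cccccc}
X&D_i&S&T&TS&SD_iS&Y_i\\\hline
\lim\Tr(\sigma X)&1&c&b&w&w&w
\end{array}
\]
\end{lemma}
\begin{proof}
The first two follow from Proposition~\ref{prop:image}. Let $b_p$ be the mean of
\[
p^{-1/2}\sum_{v\in\FF_p}\chi\big((v-x_1)(v-x_2)(v-x_3)(v-x_4)\big)
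\]
over distinct $x_1,\dots,x_4\in A$. It is bounded by Weil's theorem, so we may assume that $b_p\to b$.

Let $x,y\in A\setminus\{a_1,a_2,a_3\}$ be distinct. Substitute $u=g(v)$ in the sums defining $t(gx)$ and $\sqrt p\,(SD_iS)(gx,gy)$, and use Proposition~\ref{prop:image}. Up to $O(p^{-1/2})$, the first is the displayed sum for $a_1,a_2,a_3,x$. The second is the displayed sum for $x,y$ and two of the $a_j$. Also $Y_i$ and $SD_iS$ agree at $(gx,gy)$, and their diagonal entries are $O(1/p)$. This gives the remaining limits.

Finally, the sum over all quadruples, distinct or not, is
\[
\sum_v\Big(\sum_{x\in A}\chi(v-x)\Big)^4\ge n(n-1)^4 .
\]
Quadruples with a repetition contribute $O(n^3\sqrt p+n^2p)=O(n^4)$ by Weil's theorem. Hence $b\ge c$.
\end{proof}

\begin{lemma}\label{lem:tempered}
Let $\Theta$ be a fixed symmetric polynomial in the generators. Then $\limsup\Tr(\sigma\Theta)$ is at most the top of the spectrum of $\Theta$ on $\cH$.
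\end{lemma}
\begin{proof}
Two triples in $A$ determine a transformation $h$ taking one to the other. If $k(h)=|A\cap h^{-1}A|$, then $h$ arises from at most $k(h)^3$ pairs of triples, and the two corresponding cliques share at most $k(h)$ points of $\Omega$. By Theorem~\ref{thm:mobius},
\[
\|\sigma\|_F^2\lesssim n^{-8}\sum_{k(h)\ge3}k(h)^5\lesssim\frac{\log^5p}{p}.
\]
For even $k$, Jensen's inequality, Cauchy-Schwarz and Theorem~\ref{thm:free} give
\[
|\Tr(\sigma\Theta)|^{2k}\le\big(\Tr(\sigma\Theta^k)\big)^2\le\|\sigma\|_F^2\,p\,\tau_p(\Theta^{2k})\lesssim\log^5p\,\big(\|\Theta\|_{\cH}^{2k}+C_\Theta^kp^{-1/2}\big).
\]
Taking $k\sim\sqrt{\log p}$ shows that $\limsup|\Tr(\sigma\Theta)|\le\|\Theta\|_{\cH}$. Now add a large constant to $\Theta$.
\end{proof}

Apply Lemma~\ref{lem:tempered} to all real linear combinations of the symmetrized entries of the table. By the separating hyperplane theorem, the row of limits is approximated arbitrarily well by the values $\langle\xi,X\xi\rangle$ of a unit vector $\xi$ in a finite direct sum of copies of $\cH$. The values at the $D_i$ are close to $1$. So we may replace $\xi$ by its normalized image under $E=\frac14\sum_{D\in K}D$, and assume that $K$ fixes $\xi$.

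The calculation below is continuous in these values and ends in a strict contradiction. We therefore write as though they were attained exactly.

\subsection{The final estimate}

Label a reduced word $P_1\cdots P_kg$ by the site of $P_1$ if $k\ge1$, and by the vertex $go$ if $k=0$. This gives an orthogonal decomposition indexed by sites, which $\Gamma$ permutes. The \emph{mass} of a vector on a set of sites is the squared norm of its component there.

A site other than $o$ is either one of the six lines through $o$, or lies in one of the four branches of the tree at $o$. Let $\cB$ be the branch containing $So$. Let $\xi$ have mass $m$ at $o$, total mass $\ell$ on the six lines, and mass $r$ on each branch. Then $m+\ell+4r=1$. Put $\eta=S\xi$, let $z$ be the mass of $\eta$ at $o$, and set
\[
\theta=\|E\eta\|^2=\frac{1+3w}4 .
\]

\paragraph{The tree}
The element $S$ fixes $L_1,L_2,L_3$ and exchanges the sites in $\cB$ with all the remaining sites. So $\eta$ has mass $\ell/2$ on $\{L_1,L_2,L_3\}$ and mass $1-\ell/2-r$ on $\cB$. Let $x$ be its mass on the other three branches, and $y$ its mass on the other three lines through $o$. Then $x+y+z=r$. The group $K$ permutes the branches simply transitively and the six lines in pairs, so
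\begin{align*}
\theta&\le\tfrac14\big(\sqrt{1-\ell/2-r}+\sqrt{3x}\big)^2+\tfrac12\big(\sqrt{\ell/2}+\sqrt y\big)^2+z\\
&\le\tfrac5{14}(1-\ell/2-r)+\tfrac52x+\tfrac5{16}\ell+\tfrac52y+z .
\end{align*}
Eliminating $x+y$ and $r$, we obtain
\begin{equation}\label{eq:tree}
\theta+\tfrac{45}{112}\ell+\tfrac{15}{28}m+\tfrac32z\le\tfrac{25}{28}.
\end{equation}

\paragraph{The lines}
For any site $\lambda$, the space $\cH$ is the tensor product of $L^2(\cA_\lambda)$ with the span of the words that do not begin with a letter at $\lambda$. Take $\lambda=L_i$ and $W=Y_i+Y_i'$. This is a sum of two independent semicircular variables. So $|W|\le4$, its odd moments vanish, and its first even moments are $2$, $10$ and $70$. Hence
\[
6\,\tau\big((6-W)^{-1}\big)\le1+\frac2{36}+\frac{10}{36^2}+\frac{70}{36^3}\cdot\frac1{1-16/36}<\frac{16}{15}.
\]
By Cauchy-Schwarz, $6-W$ is at least $\frac{45}8$ times the projection onto the constants of $L^2(\cA_\lambda)$. If $\xi$ has mass $\ell_i$ on $L_i$, it follows that $6-2w\ge\frac{45}8(1-\ell_i)$. Since $\ell=2(\ell_1+\ell_2+\ell_3)$, this gives
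\begin{equation}\label{eq:lines}
\tfrac{45}{112}\ell\ge\tfrac67w-\tfrac9{56}.
\end{equation}

\paragraph{The vertex}
At $\lambda=o$ we have $T=R+R^*$, where $R$ is the shift $U_j\mapsto U_{j+1}$. It commutes with $K$, and $\|R^*\xi\|^2\le m$ and $\|R^*\eta\|^2\le z$. Since $\langle R^*\xi,\xi\rangle=b/2$ and $\langle E\eta,\xi\rangle=c$,
\[
w=\langle R^*\xi,E\eta\rangle+\langle\xi,R^*\eta\rangle\le\frac w2+\sqrt{m-b^2/4}\,\sqrt{\theta-c^2}+\sqrt z .
\]
Cauchy-Schwarz then gives
\begin{equation}\label{eq:vertex}
\tfrac{15}{28}m+\tfrac32z\ge\tfrac{15}{112}b^2+\frac{w^2}{\frac{112}{15}(\theta-c^2)+\frac83}.
\end{equation}

\paragraph{Conclusion}
We have $b^2\ge w\ge c^2\ge0.4356$. In particular, the denominator in \eqref{eq:vertex} is at most $5.6w+1.3$. Substituting \eqref{eq:lines} and \eqref{eq:vertex} into \eqref{eq:tree} yields
\[
\frac14+\frac{195}{112}w+\frac{w^2}{5.6w+1.3}\le\frac{59}{56}<1.054 .
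\]
The left-hand side increases with $w$ and exceeds $1.059$ at $w=0.4356$. This contradiction proves Theorem~\ref{thm:clique}. \qed

\section{Challenges in reaching \texorpdfstring{$o(\sqrt p)$}{o(sqrt p)}}\label{sec:challenges}

Conjecture (C) for all $a$ would give $\omega(G_p)=o(\sqrt p)$, and both statements remain open. Corollary~\ref{cor:km} gives one half of (C), namely $\lambda_{\min}(A_{p,I})\le-2\sqrt{2^a-1}+o(1)$. For the other half it only shows that outliers are rare.

Estimates that hold over all finite fields cannot remove these outliers. When $q$ is a square, Theorem~\ref{thm:necklace} still holds, but a dilate of the subfield is an independent set of size $\sqrt q$. The analogue of (C) is then false for every $a\ge2$.

Our argument uses primality through the bound $\sum_h|A\cap hA|^5\le n^{6+o(1)}$, where the sum is over the $h$ with $|A\cap hA|\ge3$. To run it on degree 3 localizations we would need the same bound for sixth powers. That bound is false for general sets, since a multiplicative subgroup gives at least $n^7$. Additional test matrices at degree 2 should lower the constant $0.66$, which we have not optimized. We do not see how they could bring it to zero.

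\end{document}
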